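# The Atiyah–Jones conjecture for all projective surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be any smooth complex projective surface. We prove that the moduli stack of stable rank $r$ bundles on $X$ has the homotopy type of a component of $\mathrm{Map}(X,BU(r))$ through a range that tends to infinity with $c_2$. This is the Atiyah–Jones conjecture for $X$, in every rank and for every polarization. For torsion-free sheaves the same holds with $BU$ in place of $BU(r)$, which gives the stabilization of Betti numbers conjectured by Coskun and Woolf.

## 1. Introduction

Atiyah and Jones [AJ] conjectured that the inclusion of the moduli space of charge $k$ instantons into the space of all connections is an equivalence through a range that grows with $k$. Taubes [Ta] proved a version in the limit $k\to\infty$ for every closed four-manifold. That result does not control any individual moduli space.

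The conjecture itself was proved for $S^4$ by Boyer, Hurtubise, Mann and Milgram [BHMM], and in higher rank by Kirwan [Ki] and Tian [Ti]. For $SU(2)$ it was proved for ruled surfaces by Hurtubise and Milgram [HM], and for rational surfaces by Gasparim [Ga]. Santos [Sa], whose paper prompted this one, proved surjectivity through degree $2k+1$ for connected sums of copies of $\overline{\mathbb{CP}}{}^2$ in the limit of infinite rank. The survey [BGR] lists the conjecture as open beyond $S^4$, ruled surfaces and rational surfaces.

For an arbitrary projective surface and large $c_2$, the moduli spaces are irreducible (Gieseker–Li [GL], O'Grady [OG]). In rank two, J. Li [Li] computed their first two Betti numbers. Coskun and Woolf [CW] conjectured that all Betti numbers of moduli spaces of sheaves stabilize to those of $\mathrm{Pic}^0(X)\times\mathrm{Hilb}^n(X)$. This was known for special classes, including many rational surfaces and K3 and abelian surfaces.

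Fix a smooth connected projective surface $X$, an ample class $H$, a rank $r\ge2$ and a class $c\in NS(X)$. Put $\mu=c\cdot H/r$. For $b\ge0$, let $\mathcal T_k^b$ be the stack of torsion-free sheaves with rank $r$, $c_1=c$, $c_2=k$ and $\mu_{\max}\le\mu+b$. The superscript $\mathrm{lf}$ denotes the locally free locus, and $\mathrm{Map}_k$ denotes the component with these Chern classes.

**Theorem A.** *Given $b$ and $f$, there is $k_0$ with the following property. Let $k\ge k_0$, and let $\mathcal U\subset\mathcal T_k^b$ be an open substack containing all $\mu$-stable sheaves. Then both classifying maps*

1. $\kappa:\mathcal U\to \mathrm{Map}_k(X,BU)$,
2. $\mathcal U^{\mathrm{lf}}\to\mathrm{Map}_k(X,BU(r))$

*are $f$-connected.*

**Corollary B (Atiyah–Jones).** *Give $X$ a Kähler metric in the class $H$. Let $\mathcal B_k$ be the space of connections on the $SU(r)$-bundle with $c_2=k$, modulo based gauge transformations. The inclusion into $\mathcal B_k$ of the irreducible anti-self-dual connections induces isomorphisms on homotopy groups and integral homology through a range that tends to infinity with $k$.*

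**Corollary C (Coskun–Woolf).** *For fixed $i$ and $k\gg0$, the $i$-th Betti number of the moduli space of Gieseker-stable sheaves is the coefficient of $t^i$ in*
$$(1-t^2)\prod_{j\ge1}\frac{(1+t^{2j-1})^{2b_1(X)}}{(1-t^{2j})^{b_2(X)+2}}.$$
*So is the $i$-th intersection Betti number of the projective moduli space of semistable sheaves.*

We do not give an explicit $k_0$, and we do not treat non-algebraic four-manifolds.

The main step is Theorem 4.1: in a compact moduli space, the sheaves that are locally free at a given point form an open set with no compactly supported cohomology in low degrees. This is a topological form of O'Grady's theorem that large complete families contain singular sheaves, and it uses his elementary modifications along a curve. The use of Lefschetz-type theorems in this problem goes back to [Li]. Section 6 adapts the irreducibility argument of [GL], and Section 7 uses Vassiliev's simplicial resolutions [Va].

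## 2. Preliminaries

We may assume that $H$ is very ample. "Bounded" and $O(1)$ mean bounded independently of $k$. "Highly connected" means $f$-connected for any prescribed $f$ once $k$ is large. The homotopy type of a quotient stack is its Borel construction. A family over a CW complex is a map to the associated topological stack.

### 2.1. Good sheaves

We use the following standard facts [HL1]. The stack $\mathcal T^b_k$ is a quotient stack of finite type. For torsion-free sheaves of bounded rank and bounded Harder–Narasimhan slopes, $\hom$ and $\mathrm{ext}^2$ are bounded, and the discriminant is bounded below. Hence $\dim\mathcal T^b_k\le 2rk+O(1)$.

Let $E\in\mathcal T_k^b$, and let $0\ne G\subsetneq E$ be saturated with $\mu(G)\ge\mu$. Riemann–Roch and the Hodge index theorem give, for bounded $j$,
$$-\chi(G,(E/G)(jH))\ge k-O(1),\qquad -\chi(E/G,G(jH))\ge k-O(1).\tag{1}$$
So the sheaves that are not $\mu$-stable form a locus of dimension at most
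$$\max_G\,\bigl(-\chi(E,E)+\chi(G,E/G)\bigr)+O(1)\le(2r-1)k+O(1).$$

The length $l$ quotients of $\mathcal O^r$ supported at one point form a variety of dimension $rl-1$ [EL]. Hence those supported on a curve have dimension at most $rl$, and all length $l$ quotients have dimension at most $(r+1)l$.

Call $E$ *good* if it is $\mu$-stable and $H^2(\mathcal End_0E^{\vee\vee})=0$. This is an open condition: a nonzero traceless map $E^{\vee\vee}\to E^{\vee\vee}\otimes K_X$ specializes, after rescaling, to a nonzero one. Let $\mathcal G_k$ be the stack of good sheaves. It is irreducible for $k\gg0$ [GL, OG].

O'Grady [OG] proved that the stable bundles with $H^2(\mathcal End_0)\neq0$ have dimension at most $\lambda k+O(\sqrt k)$, for some $\lambda<2r$. Stratifying by double duals, we obtain $\eta>0$ with
$$\dim(\mathcal T^b_k\setminus\mathcal G_k)\le(2r-\eta)k\qquad(k\gg0).\tag{2}$$

The universal sheaf has a resolution by vector bundles
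$$0\to A\xrightarrow{\ \phi\ }B\to\mathcal E\to0,$$
where $a=\operatorname{rk}A$ is as large as we like. Put $h_x(E)=\dim\ker\phi_x$. Then $\mathrm{ext}^1(\mathcal O_x,E)=h_x$ and $\hom(E,\mathcal O_x)=r+h_x$. Also, $h_x$ is the dimension of the socle of $(E^{\vee\vee}/E)_x$.

For good $E$, the group $H^2(\mathcal End E)=H^2(\mathcal O)$ injects into $\mathrm{Ext}^2(E,E)$. The local-to-global spectral sequence then shows that $\mathcal G_k$ is smooth and that $\mathrm{Ext}^1(E,E)\to H^0(\mathcal Ext^1(E,E))$ is onto. Thus:

**(V)** $\mathcal G_k$ deforms the singularities of each of its sheaves versally and independently. In particular, for finite $T\subset X$, the section $(\phi_x)_{x\in T}$ is transverse to the rank stratification.

### 2.2. Depth

A space has *virtual dimension $\ge v$* if it is locally cut out by $e$ equations in a manifold of dimension $\ge v+e$. The stack $\mathcal T^b_k$ has virtual dimension $\ge2rk-O(1)$.

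Let $Y$ have virtual dimension $\ge v$, and let $Z\subset Y$ be a closed subvariety. Local systems of arbitrary abelian groups are allowed throughout.

**(D1)** The inclusion $Y\setminus Z\to Y$ is $(v-\dim Z-1)$-connected [HaL].

**(D2)** Suppose a complex $\mathcal F$ on $Y$ is locally the pullback of an object of ${}^pD^{\ge\dim U}(U)$ along a map to a manifold $U$. Local systems are examples. Then $\mathcal F\in{}^pD^{\ge v}$, so $H^i_Z(Y,\mathcal F)=0$ for $i<v-\dim Z$.

**(D3)** Suppose $Y$ is affine over $Y'$, and $Y'$ is proper over an affine variety with fibres of dimension $\le w$. Then $H^i_c(Y,\mathcal L)=0$ for $i<v-w$ and every local system $\mathcal L$.

The last two are standard perversity estimates [KS, Ch. X; Sch, Ch. 6]. For (D2), factor the map through its graph; each equation lowers the bound by at most one. For (D3), $g_!$ is left t-exact for affine $g$, and the proper map lowers the bound by at most $w$.

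When $r=2$, **the inclusion $j$ of the locally free locus is an affine morphism.** Indeed, $R\Gamma$ of the cone of $E\to R\mathcal Hom(E,\det E)$ has cohomology only in degrees $0$ and $1$, both of dimension $\mathrm{length}(E^{\vee\vee}/E)$. In a family it is locally a square matrix, whose determinant cuts out the singular sheaves. So $j_!\mathcal L$ also satisfies the conclusion of (D2).

### 2.3. A compact model

Fix a smooth curve $D\in|H|$ and a line bundle $L$ on $D$. We always take $\deg L$ large relative to $k$. A *pair* is a torsion-free sheaf $E$ with a map $\alpha:E\to L$. Fix a rational $\epsilon$ with $0<\epsilon<1/r$. For saturated $G\subset E$ put
$$\delta(G)=\deg G-\mu\operatorname{rk}G+\epsilon\Bigl(\frac{\operatorname{rk}G}{r}-[\alpha|_G\ne0]\Bigr),$$
where a bracket is $1$ if its content is true and $0$ otherwise.

Write $G_1\vee G_2$ for the saturation of the sum. Then
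$$\delta(G_1\cap G_2)+\delta(G_1\vee G_2)\ge\delta(G_1)+\delta(G_2).\tag{3}$$
Indeed, degree satisfies this inequality, and if $\alpha$ kills $G_1$ and $G_2$ but not $G_1\vee G_2$, then saturating has raised the degree.

Hence $\delta$ has a largest maximizer $G_{\max}$. By (3), it is the unique $G$ such that $\delta(G_1)\le\delta(G)$ for all $G_1\subset G$ and $\delta(G_2)<\delta(G)$ for all $G_2\supsetneq G$.

**(S)** In a family, the triple $(\delta,\operatorname{rk},\chi)$ of $G_{\max}$ is lexicographically upper semicontinuous. On its level sets, $G_{\max}$ varies continuously in the Quot scheme.

This is the usual Harder–Narasimhan argument: take a limit in the proper Quot scheme, saturate it, and use uniqueness.

A pair is *stable* if $\alpha\neq0$ and $G_{\max}=E$. Equivalently, $E$ is $\mu$-semistable and $\alpha$ kills no nonzero saturated subsheaf of slope $\mu$. These are the framed modules of [HL2] for the stability polynomial $\epsilon n$, for which semistability implies stability. So stable pairs with our Chern classes have a **projective fine moduli space** $P_k$.

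**Lemma 2.1.** *The map $P_k\to\mathcal T^b_k$ is highly connected, uniformly over all open substacks of $\mathcal T_k^b$. For $\mathcal F$ on $\mathcal T^b_k$ as in (D2), or $\mathcal F=j_!\mathcal L$ when $r=2$, we have $H^i(P_k,\mathcal F)\cong H^i(\mathcal G_k,\mathcal F)$ for $i\le f$ and $k\gg0$.*

*Proof.* Put $\chi=\chi(E,L)$. Since $R\mathrm{Hom}(E,L)$ has amplitude $[0,1]$, the space $P_k$ has virtual dimension $\ge2rk+\chi-O(1)$.

If $E^{\vee\vee}/E$ has length $l$ along $D$, then $\hom(E,L)\le\chi+l$, and such sheaves have dimension at most $2rk-rl+O(1)$. Use (2) when $l\le\eta k/2$ and this estimate otherwise. The pairs with $E$ not good then have dimension at most $2rk+\chi-\eta k/2+O(1)$.

By (D1) and (D2) we may therefore restrict to $\mathcal G_k$. There $P_k$ is the space of nonzero $\alpha$. It retracts fibrewise to a proper family of spheres of dimension at least $2\chi-1$. Proper base change and Smale's Vietoris theorem [Sm] finish the proof. ∎

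### 2.4. Negligible spaces

A variety $Y$ with a local system $\mathcal L$ is *$f$-negligible* if $H^i_c(Y,\mathcal L)=0$ for $i<f$.

**(N1)** $Y$ is $f$-negligible if it has a finite stratification with $f$-negligible strata, or a continuous map to a variety with $f$-negligible fibres.

**(N2)** Let $Z$ be closed in an $f$-negligible $Y$. If $Z$ is $f$-negligible, so is $Y\setminus Z$. If $Y\setminus Z$ is $(f+1)$-negligible, then $Z$ is $f$-negligible.

**(N3)** A smooth affine variety of dimension $\ge f$ is $f$-negligible. So is a variety with a unipotent group action whose orbits all have dimension $\ge f$.

**(N4)** Let $Y$ map to a finite type stack whose stabilizers have dimension $\le e$ and are homotopy equivalent to products of general linear groups, as all stabilizers below are. If the fibres are $(f+2e)$-negligible, then $Y$ is $f$-negligible.

The first two rules follow from the Leray and long exact sequences. For (N3), use Artin vanishing and Rosenlicht's stratification by geometric quotients. For (N4), stratify the stack by gerbes and apply (N1) to the coarse spaces. Each stack fibre is a principal bundle over the coarse fibre. The lowest nonzero group $H_c^*$ of the base survives in its Leray spectral sequence, with a shift of at most $2e$.

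## 3. Two lemmas

Let $R=\mathbb C[[u,v]]$, with maximal ideal $\mathfrak m$. For $J=\mathfrak m^2$ or $J=u\mathfrak m$, let $U_J$ be the pro-unipotent group of automorphisms of $R$ that are the identity modulo $J$. It acts on the submodules $E\subset R^r$ of a given finite colength.

**Lemma 3.1.** *Put $Q=R^r/E$. Assume $\dim\operatorname{soc}Q\le h$ if $J=\mathfrak m^2$, and $\dim Q/uQ\le h$ if $J=u\mathfrak m$. If $l=\dim Q$ is large in terms of $f$ and $h$, then the orbit of $E$ has dimension $\ge f$.*

*Proof.* The derivations $\partial_u,\partial_v$ induce $R$-linear maps $\theta_u,\theta_v:E\to Q$. The tangent space to the orbit is the module $J\theta_u+J\theta_v$. If it has dimension less than $f$, then $\mathfrak m^fJ$ kills the images of $\theta_u$ and $\theta_v$. Their lengths are then bounded in terms of $f$ and $h$, because
$$\hom(R/\mathfrak m^j,Q)\le\dim(R/\mathfrak m^j)\cdot\dim\operatorname{soc}Q,\qquad \dim\operatorname{soc}Q\le\dim\ker(u|_Q)=\dim Q/uQ.$$

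Now pass to initial submodules for a local monomial order. Then $\mathrm{in}(E)$ is described by $r$ Young diagrams with $l$ boxes in total, and $\mathrm{in}(E+\partial_uE)\supset(\mathrm{in}(E):u)$. So the image of $\theta_u$ has length at least the total number of rows. Likewise, the image of $\theta_v$ has length at least the total number of columns. One of these numbers is at least $\sqrt l$. ∎

Let $C\in|nH|$ be smooth, and let $F$ be a vector bundle on the thickening $mC$. Let $\mathcal N_F$ be the moduli space of torsion-free $E$ with invariants $(r,c,k)$ and an isomorphism $E|_{mC}\cong F$. No stability condition is imposed.

**Lemma 3.2.** *Let $F|_C$ range over a bounded family, and fix $m$ sufficiently large. Then $\mathcal N_F$ has virtual dimension $\ge 2rk-O(1)$. It is affine over a scheme that is proper over an affine variety with fibres of dimension $\le rk+O(1)$.*

*Proof.* The first claim holds because $\mathcal N_F$ is a fibre of the restriction map to the smooth stack of bundles on $mC$.

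Choose a finite map $\pi:X\to\mathbb P^2$ with $\pi^*\ell=C$ for a line $\ell$, and put $\mathcal A=\pi_*\mathcal O_X$. After a twist, $\pi_*(F|_C)=\bigoplus\mathcal O_\ell(a_i)$ with $0\le a_i\le s$ and $s$ bounded.

Replace $\pi_*E$ by the kernel of its projection onto the top-degree summand of its restriction to $\ell$. The new restriction splits, and its top degree is lower by one. After $s$ steps we obtain a sheaf $E^\flat$, trivial on $\ell$, with
$$\pi_*E(-s)\subset E^\flat\subset\pi_*E,\qquad c_2(E^\flat)=k'=k+O(1).$$

All choices can be made once, on $\pi_*F$. Put $m'=m-s$. We get an isomorphism $\psi:E^\flat|_{m'\ell}\cong\Psi$ with a fixed bundle $\Psi$. We also get a multiplication map $\beta:\mathcal A(-s)\otimes E^\flat\to E^\flat$, whose restriction to $m'\ell$ is a fixed map $\beta_0$.

Let $\mathcal N'$ parametrize all triples $(E^\flat,\psi,\beta)$ in which $\beta$ restricts to $\beta_0$ and makes $E^\flat$ an $\mathcal A$-module off $\ell$. The map $\mathcal N_F\to\mathcal N'$ is affine. Indeed, $\pi_*E$ is the preimage in $E^\flat(s)$ of a fixed subsheaf of $\Psi(s)|_{s\ell}$, and $\beta$ determines its module structure. The remaining datum is a homomorphism $\pi_*E\to\pi_*F$ subject to closed conditions.

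Let $M$ be the moduli space of torsion-free sheaves on $\mathbb P^2$ trivialized on $\ell$, with the invariants of $E^\flat$. For large $m$ and every $E^\flat\in M$, filtering by order of vanishing along $\ell$ gives
$$\mathrm{Hom}(E^\flat,\ker(\Psi\to\Psi|_\ell))=0,\qquad\mathrm{Hom}(\mathcal A(-s)\otimes E^\flat,E^\flat(-m'))=0.$$
So $\psi$ and $\beta$ are unique when they exist. In a one-parameter family they cannot have a pole, since the leading coefficient would be a nonzero element of one of these groups. Thus $\mathcal N'\to M$ is proper and injective.

There is a projective map from $M$ to an affine variety, whose fibres fix the framed double dual and the cycle of singularities [NY]. By the same vanishing, the framed double dual determines $\beta$. So a fibre in $\mathcal N'$ injects into the space of quotients of one rank $r$ bundle on $X\setminus C$, of length at most $k'$, supported on a fixed finite set. This has dimension at most $rk'$. ∎

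## 4. The vanishing theorem

A superscript $T$ denotes the locus of sheaves that are locally free at every point of $T$.

**Theorem 4.1.** *Given $f$ and $p$, the following hold for $k\gg0$, uniformly in $T$, $D$ and $L$.*

*(a) If $T\subset X\setminus D$ and $1\le|T|\le p$, then $P_k^T$ is $f$-negligible for every local system.*

*(b) If $r=2$, then $P_k^{\mathrm{lf}}$ is $f$-negligible for every local system.*

*Proof.* We prove (a), and give the changes for (b) at the end.

Choose a smooth $C\in|nH|$ containing $T$, with $n\ge2$ depending only on $p$. Choose a line bundle $N$ on $C$ of degree $-\nu$. The constants are chosen in the order $\nu,l_0,m,b,k$. Each depends only on $f$, $p$, the fixed data $(X,H,r,c)$ and the earlier constants.

By Lemma 2.1, the local system extends to $\mathcal T_k^{b,T}$. For large $b$ it is therefore defined on all the families below, including their unstable members.

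Let
$$V=\{(E,\alpha,s):(E,\alpha)\in P_k^T,\ s\in\mathrm{Hom}(E,N)\}.$$
Its zero section is $P^T_k$. By (N2), it suffices to show that $V\setminus P_k^T$ is $(f+1)$-negligible and that $V$ is $f$-negligible.

**Step 1: the locus $s\ne0$.** Stratify by the degree of the image $N'\subset N$ of $s$. Map each stratum to the stack of triples $(N',E',\alpha')$, where $E'=\ker s$ and $\alpha'=\alpha|_{E'}$. The slopes of $E'$, and hence the dimensions of the stabilizers, are bounded independently of $\nu$. By (N4), it suffices to show that each nonempty fibre is $f'$-negligible, for any given $f'$, when $\nu$ is large.

Extensions $E_t$ of $N'$ by $E'$ are classified by
$$t\in\mathrm{Ext}^1(N',E')=\mathrm{Hom}(N',E'(C)|_C).$$
The map $\alpha'$ extends to $E_t$, necessarily uniquely, when $t$ lies in the kernel $U$ of the map to $\mathrm{Ext}^1(N',L)$. This kernel has codimension at most $C\cdot D$. The sheaf $E_t$ is torsion-free and locally free at $T$ exactly when $t$ lies in
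$$O=\{t: t(x)\ne0\text{ for all }x\in T\}.$$
Here we use that $T$ is nonempty. Our fibre is the stable locus in $U\cap O$.

For saturated $G\subset E'$, let $U_G\subset U$ be the linear subspace of those $t$ whose image lies generically in $G(C)|_C$. The saturation $G_t$ of $G$ in $E_t$ satisfies
$$\delta(G_t)=\delta'(G)+(C\cdot H)\,[t\in U_G],$$
where $\delta'$ does not depend on $t$. Since some $t$ is stable, $\delta'\le0$.

For $t\in U\cap O$, let $G(t)\subset E'$ correspond to $G_{\max}\subset E_t$. Then $t\in U_{G(t)}$. Otherwise the maximum of $\delta$ would be at most $0$, forcing $G(t)=E'$, and $U_{E'}=U$.

Call $G$ *special* if $G=G(t_0)$ for some $t_0$. A special $G$ is nonzero and satisfies
$$\delta'(G)\ge-C\cdot H,\qquad\delta'(G_2)<\delta'(G)\quad\text{for all }G_2\supsetneq G.$$
The first inequality and Riemann–Roch on $C$ give $\dim U_G\ge\nu-O(1)$, with a constant independent of $\nu$. The set $U_G\cap O$ is invariant under translation by $\{t\in U_G:t|_T=0\}$. By (N3), it is $f'$-negligible for large $\nu$.

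If $t\in U_G\cap O$, then (3) gives $\delta'(G\vee G(t))\ge\delta'(G)$, so $G(t)\subset G$. Writing $U_G^\circ=\{t:G(t)=G\}$, we get
$$U_G\cap O=U^\circ_G\ \sqcup\coprod_{G_1\subsetneq G\text{ special}}U^\circ_{G_1}.$$
The second part is closed. The argument for (S), applied in the Quot scheme of $E'$, stratifies it by the numerical invariants of $G(t)$, and $t\mapsto G(t)$ is continuous on each stratum. By induction on the rank, (N1) and (N2), every $U_G^\circ$ is $f'$-negligible. Our fibre is $U^\circ_{E'}$.

**Step 2: reduction to bounded restrictions.** Now $\nu$ is fixed. Where $\hom(E,N)\ge f$, the fibres of $V\to P^T_k$ are $f$-negligible. Over each remaining level set of $\hom(E,N)$, the space $V$ is a vector bundle. It therefore suffices to show that these level sets are $f$-negligible. Fix one.

Let $E\subset\hat E\subset E^{\vee\vee}$ be such that $Q=\hat E/E$ is the part of $E^{\vee\vee}/E$ supported on $C$. Stratify by the length $l$ of $Q$. On each reduced stratum, $\hat E$ and $Q$ form flat families.

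The torsion-free quotient of $E|_C$ is $\bar F=\ker(\hat E|_C\to Q|_C)$. We have
$$f>\hom(\bar F,N)\ge\max\bigl\{\hom(\hat E|_C,N),\ \chi(\hat E|_C,N)+\operatorname{length}(Q|_C)\bigr\}.$$
So the bundles $\hat E|_C$ form a bounded family, and the length of $Q|_C$ is bounded.

**Step 3: we may assume that $\alpha$ extends to $\hat E$.** This is a closed condition, and we show that its complement is negligible. By (N4) we may fix $E$ and vary $\alpha$ in
$$O'=\mathrm{Hom}(E,L)\setminus\mathrm{Hom}(\hat E,L).$$
Let $G(\alpha)$ be the largest saturated subsheaf of slope $\mu$ killed by $\alpha$, or zero if there is none.

Let $G\subsetneq E$ be zero or saturated of slope $\mu$, and let $\hat G$ be its saturation in $\hat E$. Then
$$\{\alpha\in O':G(\alpha)\supset G\}=\mathrm{Hom}(E/G,L)\cap O'.$$
This set is invariant under translation by $\mathrm{Hom}(\hat E/\hat G,L)$, which has dimension at least $\deg L-O(1)$. Descending induction on the rank of $G$, using (S), (N1) and (N2) as in Step 1, shows that each set $\{\alpha\in O':G(\alpha)=G\}$ is negligible to any prescribed order. The stable locus is the case $G=0$.

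From now on $\alpha\in\mathrm{Hom}(\hat E,L)$. Then $(E,\alpha)$ is stable if and only if $(\hat E,\alpha)$ is.

**Step 4: $l>l_0$.** After stratifying, use (N1) to fix $(\hat E,\alpha)$, the support cycle of $Q$, and the quotient $\hat E\to Q|_C$. Since $Q|_C$ has bounded length, $Q$ has large length at some point when $l_0$ is large. Choose coordinates there with $C=\{u=0\}$, and trivialize $\hat E$. The group $U_{u\mathfrak m}$ acts on the fibre. By Lemma 3.1 and (N3), the fibre is $f$-negligible.

**Step 5: $l\le l_0$.** Choose $m\ge l_0$ as in Lemma 3.2. By (N4) we may fix $F=\hat E|_{mC}$ and its quotient $Q$. The fibre is the stable locus in
$$Y=\{(\hat E,\alpha):\hat E\in\mathcal N_F,\ \alpha\in\mathrm{Hom}(\hat E,L)\},$$
where $c_2(\hat E)=k-l$. Restriction to $C$ bounds $\mu_{\max}$ on $\mathcal N_F$. We choose $b$ to cover these sheaves and those of Step 1.

The space $Y$ is affine over $\mathcal N_F$ and has virtual dimension $\ge2rk-O(1)$. By Lemma 3.2 and (D3), both $Y$ and its zero section are $((r-1)k-O(1))$-negligible. Hence so is the locus $\alpha\ne0$. It remains to remove its unstable part.

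Stratify that part by (S). On a stratum, use (N4) to fix:

- the sheaves $G=G_{\max}$ and $G''=\hat E/G$;
- the sequence $0\to G|_{mC}\to F\to G''|_{mC}\to0$;
- the map $\alpha|_G$ if it is nonzero, and otherwise the induced map $G''\to L$.

By the characterization of $G_{\max}$ in §2.3, every extension with these data lies in the stratum. The extensions with the given restriction to $mC$ form a torsor under $\mathrm{Ext}^1(G'',G(-mC))$. When $\alpha|_G\ne0$, extending it imposes at most $\mathrm{ext}^1(G'',L)$ affine-linear conditions and adds $\hom(G'',L)$ parameters.

Since $\chi(G'',L)\ge0$, inequality (1) shows that each nonempty fibre is an affine space of dimension at least $k-O(1)$. This proves (a).

**Changes for (b).** Replace "locally free at $T$" by "locally free" throughout. In Step 1, $O$ becomes the set of nowhere vanishing sections of a rank two bundle on $C$. In a linear space of sections of dimension at least $3$, those with a zero form a hypersurface or the whole space. So $U_G\cap O$ is empty or smooth affine of large dimension. Steps 3 and 4 are not needed, since $l=0$. In Step 5, each space is replaced by its locally free locus, whose inclusion is affine by §2.2. So (D3) and (N3) still apply. ∎

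**Corollary 4.2.** *For $k\gg0$ and $T$ as in (a), every level set of $(h_x)_{x\in T}$ in $P_k$ on which all $h_x\le f$ is $f$-negligible for every local system.*

*Proof.* Stratify by the lengths $l_x$ of $E^{\vee\vee}/E$ at the points of $T$. Each stratum is a fibre bundle over $P^T_{k-\sum l_x}$, with fibre a product of subsets of punctual Quot schemes. If some $l_x$ is large, the fibre is $f$-negligible by Lemma 3.1 with $J=\mathfrak m^2$. Otherwise apply Theorem 4.1(a) to the local systems formed by the compactly supported cohomology of the fibres. ∎

## 5. Two consequences

For $y\notin D$, let $W_y$ be the variety of exact sequences
$$0\to E\to E'\to\mathcal O_y\to0\qquad\text{with }(E',\alpha)\in P_k.$$
It projects to $P_k$ and to $P_{k+1}$.

**Proposition 5.1.** *For $k\gg0$, both projections induce isomorphisms on cohomology in degrees $\le f$, for every local system on the target. The projection to $P_k$ is an isomorphism on $\pi_1$.*

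*Proof.* The fibres are $\mathrm{Hom}(E',\mathcal O_y)\setminus0$ and $\mathrm{Ext}^1(\mathcal O_y,E)\setminus0$. Retracting to unit spheres makes each projection a proper map $g$. Where $h_y=h$, the cone of $\mathcal L\to Rg_*g^*\mathcal L$ is a local system placed in degree $2(r+h)-1$ or $2h-1$, respectively.

The target is compact, so the cohomology of this cone is built from the compactly supported cohomology of the level sets. Large $h$ contributes only in high degrees. Small $h$ contributes only in high degrees by Corollary 4.2. The last claim follows from [Sm], since the spheres over $P_k$ have dimension at least $3$. ∎

For finite $T\subset X$, let $I_T\to\mathcal G_k$ be the bundle with fibre $\prod_{x\in T}\mathrm{Inj}(A_x,B_x)$.

**Proposition 5.2.** *The map $\phi:\mathcal G_k^T\to I_T$ is highly connected, uniformly for $|T|\le p$.*

*Proof.* Both spaces have the fundamental group of $\mathcal G_k$. Indeed, the complement of $\mathcal G^T_k$ has codimension $r+1$, and Stiefel manifolds here are simply connected. So it suffices to compare cohomology with coefficients in a local system $\mathcal L$ on $\mathcal G_k$. By (D1), $\mathcal L$ extends to $\mathcal T^b_k$.

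Let $j:\mathrm{Inj}(A_x,B_x)\to\mathrm{Hom}(A_x,B_x)$ be the inclusion of bundles over $\mathcal T_k^b$, and let $g$ be the projection of the first bundle. Put $K'_x=Rg_*\mathbb Z$ and $K_x=\phi_x^*Rj_*\mathbb Z$. Where $h_x=h$, the natural map $K_x'\to K_x$ is on stalks the restriction
$$H^*(U(a+r)/U(r))\to H^*(U(h+r)/U(r)).$$
So on this level set its cone $\mathcal C_x$ has locally constant, torsion-free cohomology, in degrees $\ge2h$.

Choose $D$ disjoint from $T$. The cone of $\bigotimes_TK'_x\to\bigotimes_TK_x$ is filtered by the complexes
$$\bigotimes_{x\in T'}\mathcal C_x\otimes\bigotimes_{x\in T\setminus T'}K'_x,\qquad\emptyset\ne T'\subset T.$$
Tensor with $\mathcal L$, and stratify $P_k$ by $(h_x)_{x\in T'}$. If some $h_x>f$, the complex lives in high degrees. Otherwise Corollary 4.2 applies. So the cone has no low-degree cohomology on $P_k$.

Both tensor products satisfy (D2), so Lemma 2.1 transfers this to $\mathcal G_k$. There, by (V), they compute the cohomology of $I_T$ and of $\mathcal G^T_k$. ∎

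## 6. Proof of Theorem A(1)

**Lemma 6.1.** *Let $E$ range over a bounded family of torsion-free sheaves of rank $\rho\ge2$, and fix $j$. For $n\gg0$, the maps $\mathcal O(-n)^{\rho-1}\to E$ that drop rank along a curve have codimension $\ge j$. All other maps are injective with torsion-free cokernel.*

*Proof.* Choose $2j$ ample curves that avoid the singularities of $E$, with no three concurrent. Any curve meets their union in at least $j$ points. Dropping rank at a point has codimension two, and each point moves in one dimension. For $n\gg0$, the conditions at any $j$ points are independent. The last claim holds because a vector bundle has no nontrivial torsion-free extension by a sheaf of finite length. ∎

By general position, such maps can be chosen continuously over any finite complex of dimension less than $2j$.

Let $\mathcal Z_m$ be the stack of sheaves of length $m$ on $X$. Adding a skyscraper sheaf gives maps $\mathcal Z_m\to\mathcal Z_{m+1}$.

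**Lemma 6.2.** *For $i\ge1$, the K-theory class identifies $\operatorname{colim}_m\pi_i\mathcal Z_m$ with the kernel of*
$$\det:\pi_i\mathrm{Map}(X,BU)\to\pi_i\mathrm{Map}(X,BU(1)).$$

*Proof.* Write $\mathcal Z_m=[R_m/GL_m]$, where $R_m$ parametrizes sheaves with a basis of sections. It contains the space $F_m$ of sheaves $\bigoplus V_x\otimes\mathcal O_x$ given by orthogonal decompositions $\mathbb C^m=\bigoplus V_x$.

Restrict the supports to a finite disjoint union of coordinate balls. Scaling in each ball shows that $F_m\to R_m$ becomes an equivalence. These open sets form a basis-like cover, so $F_m\to R_m$ is a weak equivalence [Mc, Theorem 6].

Under direct sum, $\coprod_m(F_m)_{hU(m)}$ is Segal's configuration model for connective K-homology [Se1]. Its group completion is $\Omega^\infty(ku\wedge X_+)$. The telescope already computes a component of the group completion, because permutation matrices lie in the connected groups $U(m)$.

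The K-theory class respects direct sums and sends $V\otimes\mathcal O_x$ to $[V]\cdot[\mathcal O_x]$. It is therefore induced by the $ku$-linear map $ku\wedge X_+\to KU^{X_+}$ given by $[\mathcal O_\Delta]\in K^0(X\times X)$. By the Koszul resolution, this is the Thom class of the diagonal, so the map is Poincaré duality. It identifies $ku_i(X)$ with $\pi_i\mathrm{Map}(X,BSU)$, since $BSU=\Omega^\infty\Sigma^4ku$. Finally, $BU\simeq BSU\times BU(1)$. ∎

We also use that each component of the Picard stack maps by an equivalence to a component of $\mathrm{Map}(X,BU(1))$.

**A construction.** Let $Q$ be a family of length $m$ sheaves over a finite complex, and fix an integer $n$. Choose $\rho\gg0$ and then $q\gg0$, and put
$$A_0=\mathcal O(-n-q\rho)^{\rho-1},\qquad B_0=\mathcal O(-n-q(\rho-1))^{\rho}.$$
By general position, choose a family of surjections $\varphi:B_0\to Q$. After a twist, the kernels are colength $m$ subsheaves of $\mathcal O^\rho$, a family independent of $q$. So Lemma 6.1 gives a family of maps $A_0\to\ker\varphi$ of maximal rank off finite sets. We obtain exact sequences
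$$0\to J'\to J\xrightarrow{\ \varphi\ }Q\to0,\qquad J=B_0/A_0.\tag{4}$$
Here $J$ and $J'$ are torsion-free of rank one, with determinant $\mathcal O(-n)$. The family $J$ has constant K-theory class.

By Proposition 5.1, the correspondence $W_y$ defines a surjection $\pi_1P_k\to\pi_1P_{k+1}$. It commutes with $\kappa$, up to translation by the constant class $[\mathcal O_y]$. We call passing through $W_y$ *stabilization at $y$*.

**Claim.** *Let $1\le i\le f$ and $k\gg0$. A class in $\pi_iP_k$ killed by $\kappa$ becomes null after finitely many stabilizations.*

*Proof.* Fix $x\notin D$. Through our range, $I_{\{x\}}$ is the homotopy pullback of $BU(r)\to BU$. So by Proposition 5.2 and Lemma 2.1, the class is represented by a family $E$ over $S^i$ that is locally free at $x$, with $E|_x$ a trivial bundle.

By Lemma 6.1, choose $\mathcal O(-n)^{r-1}\to E$ with prescribed independent values at $x$. This gives
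$$0\to\mathcal O(-n)^{r-1}\to E\to I_Z\otimes\Lambda\to0,\qquad x\notin Z.$$
Scaling the extension class gives a homotopy to the split family. This homotopy stays locally free on a small ball $U$ around $x$, which we take disjoint from $D$. The family of line bundles $\Lambda$ is null-homotopic, and $Q=\mathcal O_Z\otimes\Lambda$ has null K-theory class.

Frame the sheaves of the homotopy over $U$, compatibly with the splitting at its end. We can then stabilize the whole homotopy at distinct points of $U$, using either the first or the last coordinate.

First use the last coordinate. This adds constant skyscrapers to $Q$. By Lemma 6.2, after sufficiently many steps $Q$ extends over the disc $D^{i+1}$. Apply (4) over this disc.

Next use the first coordinate, turning the first summand into a constant sheaf $I_Y(-n)$ with $|Y|=c_2(J)$. The Hilbert scheme is connected and $J$ extends over the disc. So this constant family is homotopic to $J|_{S^i}$.

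Let $\pi:\Lambda\to Q$ be the quotient map. For $0\le\theta\le\pi/2$, the maps
$$(\sin\theta\cdot\varphi,\ \cos\theta\cdot\pi):J\oplus\Lambda\to Q$$
are surjective. Their kernels give a homotopy from $J\oplus(I_Z\otimes\Lambda)$ to $J'\oplus\Lambda$, which is null-homotopic.

Adding $\mathcal O(-n)^{r-2}$, we have contracted the stabilized family inside $\mathcal T^b_{k'}$. Here $b$ depends only on the first homotopy, while $k'$ can be made arbitrarily large by adding more points to $Q$. Enlarge $L$ to a line bundle containing it, as needed for $k'$. By Lemma 2.1, the stabilized family is null in $P_{k'}$. ∎

The kernel of $\kappa$ on $\pi_1P_k$ is finitely normally generated, since its image is finitely generated abelian. Apply the Claim to a finite set of normal generators, using one sequence of points for all of them. It follows that $\kappa$ is injective on $\pi_1P_{k'}$ for all large $k'$.

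Both projections in Proposition 5.1 are then isomorphisms on $\pi_1$, and hence highly connected. So stabilization is an isomorphism on $\pi_i$ for $i\le f$ and $k\gg0$. The Claim now shows that $\kappa$ is injective on these groups.

For surjectivity, Lemma 6.2 writes any element of $\pi_i\mathrm{Map}_k(X,BU)$ as $[\Lambda]-[Q]$ up to a constant, with $c_1(\Lambda)=c$. Apply (4) over $S^i$ with $n=0$. The family $J'\oplus\mathcal O^{r-2}\oplus\Lambda$ realizes the element in $\mathcal T^b_{k'}$, with $b$ fixed and $k'$ arbitrarily large. Lemma 2.1 and stabilization realize it in $P_k$.

Thus $P_k\to\mathrm{Map}_k(X,BU)$ is highly connected. Lemma 2.1, (D1) and (2) give the same for $\mathcal G_k$ and for $\mathcal U$. ∎

## 7. From sheaves to bundles

Let $S\to\mathcal G_k$ be the bundle of nonzero vectors in $H^0(E(n_0))$, with $n_0\gg0$. It is a smooth variety, and the projection has highly connected fibres.

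Let $\Gamma\to S$ be the bundle whose fibre at $s$ is the space of continuous, everywhere injective bundle maps $A_s\to B_s$ over $X$. The Stiefel manifold $U(a+r)/U(r)$ approximates the fibre of $BU(r)\to BU$. So for large $a$, the space $\Gamma$ approximates the homotopy pullback
$$S\times_{\mathrm{Map}(X,BU)}\mathrm{Map}(X,BU(r)).$$
By Theorem A(1), the cokernel map $\Gamma\to\mathrm{Map}_k(X,BU(r))$ is highly connected. It remains to study $\phi:S^{\mathrm{lf}}\to\Gamma$.

**Proposition 7.1.** *Given $p$, for $k\gg0$ we have $H_i(\Gamma,S^{\mathrm{lf}};\mathcal L)=0$ for $i<p$ and every local system $\mathcal L$ on $S$.*

*Proof.* For $n\gg0$, let $V=V_n$ be the vector bundle over $S$ with fibre
$$H^0(\mathcal Hom(A_s,B_s)(n))\otimes\overline{H^0(\mathcal O(n))}.$$
Using the Fubini–Study metric, regard its elements as continuous maps $A_s\to B_s$. These bundles increase with $n$ and contain the section $\phi$. Their union is fibrewise dense by Stone–Weierstrass. So it suffices to treat the open set $V^{\mathrm{inj}}$ of everywhere injective maps, for all large $n$.

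Take $n$ so large that evaluation at any $p+1$ points is onto. Put $d=\dim_{\mathbb R}V$ and $\Delta=V\setminus V^{\mathrm{inj}}$. Regard $S$ as a submanifold of $V$ through $\phi$, of real codimension $e$. Let $\mathcal C$ be the cone of the Gysin map $\mathcal L_S[-e]\to\mathcal L_V$. For open $U\subset V$, Poincaré duality gives
$$H_c^{d-i}(U,\mathcal C)=H_i(U,U\cap S;\mathcal L).$$
This vanishes for $U=V$. So we must show that $H^{d-i}_c(\Delta,\mathcal C)=0$ for $i\le p$.

Let $\mathcal P$ be the space of probability measures on $X$ supported on at most $p$ points. It is compact and semialgebraic, of dimension less than $5p$. Define the closed set
$$\tilde\Delta=\{(v,\tau)\in V\times\mathcal P: v\text{ is non-injective at every point of }\operatorname{supp}\tau\}.$$

The fibre of $\tilde\Delta\to\mathcal P$ over a measure with support $T$ is $V\setminus\bigcup_{x\in T}V^x$, where $V^x$ consists of the maps injective at $x$. For $T'\subset T$, the intersection $\bigcap_{x\in T'}V^x$ is an affine-space bundle over the pullback of $I_{T'}$. By Proposition 5.2 and Mayer–Vietoris, the fibre has $H_c^{d-i}(-,\mathcal C)=0$ for $i\le6p$, once $k\gg0$. Hence $H_c^{d-i}(\tilde\Delta,\mathcal C)=0$ for $i\le p$.

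The map $\tilde\Delta\to\Delta$ is proper. Its fibre is a simplex unless $v$ is non-injective at more than $p$ points. Non-injectivity at one point has real codimension $2(r+1)$. So the exceptional fibres have a union of dimension at most
$$d+4(p+1)-2(r+1)(p+1)+(p-1)\le d-p-3.$$
By (V), the same estimate holds over $S$, with $d-e$ in place of $d$. Therefore $\tilde\Delta$ and $\Delta$ have the same groups $H_c^{d-i}(-,\mathcal C)$ for $i\le p$. ∎

If $r\ge3$, then $S\setminus S^{\mathrm{lf}}$ has complex codimension $r-1\ge2$, and the fibres of $\Gamma\to S$ are simply connected. So both spaces have fundamental group $\pi_1S$. Proposition 7.1 and the Hurewicz theorem show that $S^{\mathrm{lf}}\to\Gamma$ is highly connected. With (D1) and (2), this proves Theorem A(2) for $r\ge3$.

## 8. Rank two

When $r=2$ the singular sheaves form a divisor, and we must control its meridian.

Let $M_k$ be the coarse space of the $\mathbb G_m$-gerbe $\mathcal G_k$. It is smooth, of complex dimension $d$, say. Passing to it changes neither fundamental groups nor the vanishing of low-degree cohomology. Let $j:M_k^{\mathrm{lf}}\to M_k$ be the inclusion, with complement $\partial$. Theorem 4.1(b) and Lemma 2.1 give, for $k\gg0$ and every local system $\mathcal L$ on $M_k^{\mathrm{lf}}$,
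$$H^i(M_k,j_!\mathcal L)=0\qquad(i\le f).\tag{5}$$

Let $\Sigma_l\subset\partial$ be the locus where $E^{\vee\vee}/E$ has length $l$. It is a bundle of Quot schemes over $M_{k-l}^{\mathrm{lf}}$ and has codimension at least $l$. Since $\Sigma_1$ is irreducible, so is $\partial$. Let $\gamma$ be a meridian of $\partial$.

**Lemma 8.1.** *For $k\gg0$, the element $\gamma$ is central in $\pi_1M_k^{\mathrm{lf}}$.*

*Proof.* Remove from $M_k$ the closure of the locus where $l\ge3$ or some singular point has length at least $2$. This has codimension at least $3$. By (D2) and (5), the remaining open set $M'$ has $H^1(M',j_!\mathcal L)=0$. By (V), the divisor $\partial'=\partial\cap M'$ has only double normal crossings.

At each crossing, the two local meridians are equal in $\pi_1M_k^{\mathrm{lf}}$. To see this, keep $E^{\vee\vee}$ fixed and bring the two singular points together, so that the sheaf approaches one with local form $(u,v^2)\oplus\mathcal O$. Its versal deformation is the cokernel of
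$$(u+a_0+a_1v,\ \ v^2+b_0+b_1v,\ \ c_0+c_1v):\mathcal O\to\mathcal O^3.$$
This is locally free exactly when the last two polynomials are coprime. So the local complement is equivalent to the space of based rational functions of degree two. Its fundamental group is $\mathbb Z$, detected by the resultant [Se2]. The two meridians therefore agree.

Let $\mathcal L$ have stalks $\mathbb Z[\pi_1(M_k^{\mathrm{lf}},z)]$, with monodromy given by conjugation. The local meridian is a well-defined section of $j_*\mathcal L$ along $\partial'$. Since $H^1(M',j_!\mathcal L)=0$, it extends to a global section of $\mathcal L$. So $\gamma$ is invariant under conjugation. ∎

**Lemma 8.2.** *Fix $i$. For $k\gg0$, we have $H_i(M_k^{\mathrm{lf}},\mathcal L)=0$ whenever $\gamma-1$ acts invertibly on $\mathcal L$.*

*Proof.* We use induction on $i$. Applying Verdier duality to (5), with coefficients $\mathrm{Hom}(\mathcal L,\mathbb Q/\mathbb Z)$, gives $H_c^{2d-i}(M_k,Rj_*\mathcal L)=0$. It therefore suffices to prove
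$$H_c^{2d-i-1}(\partial,Rj_*\mathcal L)=0.\tag{6}$$

Put $\mathcal F=R^qj_*\mathcal L|_{\Sigma_l}$. It vanishes for $l=1$, since $\gamma-1$ is invertible. Since $j$ is affine, its nonzero stalks lie on a set of dimension $\sigma\le d-\max(q,l)$. If $l\ge i+2$, then $\mathcal F$ contributes only in total degrees at most $2\sigma+q\le2d-i-2$.

Suppose $2\le l\le i+1$, and map $\Sigma_l$ to $\mathrm{Sym}^lX$. Each fibre is a bundle $g$ of products of punctual Quot schemes over $M^{\mathrm{lf}}_{k-l}$. In a local trivialization, the singularities are constant along the base. So by (V), the sheaves $R^ng_!\mathcal F$ are local systems.

This bundle extends across the general boundary point of $M_{k-l}$, where one new simple singularity appears away from the given ones. By (V), the locally free locus near such a sheaf is a product with a punctured disc. Hence the monodromy of $R^ng_!\mathcal F$ around that boundary is induced by the central automorphism $\gamma$ of $\mathcal L$. The induction hypothesis applies to these local systems.

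Poincaré duality on $M^{\mathrm{lf}}_{k-l}$ and the two Leray spectral sequences now give $H^n_c(\Sigma_l,\mathcal F)=0$ for $n>2\sigma-i$. So $\mathcal F$ contributes only in total degrees at most $2\sigma-i+q\le2d-i-2$. This proves (6). ∎

*Proof of Theorem A(2) for $r=2$.* By Lemma 8.1, the kernel of $\pi_1S^{\mathrm{lf}}\to\pi_1S$ is the cyclic group generated by $\gamma$. The kernel of $\pi_1\Gamma\to\pi_1S$ is also cyclic, because the fibre has fundamental group $H^4(X;\pi_5(U/U(2)))=\mathbb Z$. Proposition 7.1, with $\mathcal L=\mathbb Z[\pi_1S]$, identifies these two kernels. Hence $\pi_1S^{\mathrm{lf}}\cong\pi_1\Gamma$. Call this finitely generated nilpotent group $\Pi$.

Suppose the pair $(\mathrm{Map}_k(X,BU(2)),S^{\mathrm{lf}})$ has nonzero homology with coefficients in $\mathbb Z[\Pi]$ in some degree at most $f$. Let $K$ be the lowest such group. It is a finitely generated $\mathbb Z[\Pi]$-module. Proposition 7.1 gives
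$$K/(\gamma-1)K=0.$$

The mapping space is nilpotent, so $\gamma-1$ acts nilpotently on each homology group of its universal cover. Together with Lemma 8.2, this gives $K[(\gamma-1)^{-1}]=0$. Since $\gamma$ is central and $K$ is finitely generated, a power of $\gamma-1$ kills $K$. Thus $K=0$, a contradiction.

The Hurewicz theorem, (D1) and (2) finish the proof. ∎

## 9. Proofs of the corollaries

*Proof of Corollary B.* Take $c=0$, and let $\mathcal U$ be the $\mu$-stable locus. The determinant map from $\mathcal U^{\mathrm{lf}}$ to the Picard stack becomes a product after pullback along $\Lambda\mapsto\Lambda^r$. So its homotopy fibre is the stack $\mathcal S$ of stable bundles with trivialized determinant. Theorem A(2) shows that $\mathcal S\to\mathrm{Map}_k(X,BSU(r))$ is highly connected.

By Donaldson's correspondence [Do], $\mathcal S$ has the homotopy type of the homotopy quotient by $SU(r)$ of the based moduli space of irreducible instantons. The corresponding quotient of $\mathcal B_k$ is $\mathrm{Map}_k(X,BSU(r))$. Take homotopy fibres over $BSU(r)$. ∎

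*Proof of Corollary C.* The rational cohomology of $\mathrm{Map}_k(X,BU)$ is free graded-commutative. It has $2b_1(X)$ generators in each odd degree and $b_2(X)+2$ generators in each positive even degree.

The stack of Gieseker-stable sheaves is a $\mathbb G_m$-gerbe over its coarse space. The determinant of the universal sheaf at a point has weight $r\neq0$, so Leray–Hirsch applies rationally. Passing to the coarse space therefore multiplies the Poincaré series by $1-t^2$. Theorem A(1) gives the first claim.

The same series describes the smooth good locus in low degrees. By (2), its complement in the projective moduli space has codimension tending to infinity. Below that codimension, intersection cohomology equals the cohomology of the good locus. ∎

## References

[AJ] M. Atiyah, J. Jones, *Topological aspects of Yang–Mills theory*, Comm. Math. Phys. 61 (1978).

[BGR] E. Ballico, E. Gasparim, F. Rubilar, *25 open questions about vector bundles and their moduli*, arXiv:2106.06434.

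[BHMM] C. Boyer, J. Hurtubise, B. Mann, R. Milgram, *The topology of instanton moduli spaces I*, Ann. of Math. 137 (1993).

[CW] I. Coskun, M. Woolf, *The stable cohomology of moduli spaces of sheaves on surfaces*, J. Differential Geom. 121 (2022).

[Do] S. Donaldson, *Anti self-dual Yang–Mills connections over complex algebraic surfaces and stable vector bundles*, Proc. London Math. Soc. 50 (1985).

[EL] G. Ellingsrud, M. Lehn, *Irreducibility of the punctual quotient scheme of a surface*, Ark. Mat. 37 (1999).

[Ga] E. Gasparim, *The Atiyah–Jones conjecture for rational surfaces*, Adv. Math. 218 (2008).

[GL] D. Gieseker, J. Li, *Moduli of high rank vector bundles over surfaces*, J. Amer. Math. Soc. 9 (1996).

[HaL] H. Hamm, Lê D. T., *Rectified homotopical depth and Grothendieck conjectures*, The Grothendieck Festschrift II, 1990.

[HL1] D. Huybrechts, M. Lehn, *The Geometry of Moduli Spaces of Sheaves*, 2nd ed., Cambridge, 2010.

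[HL2] D. Huybrechts, M. Lehn, *Framed modules and their moduli*, Internat. J. Math. 6 (1995).

[HM] J. Hurtubise, R. Milgram, *The Atiyah–Jones conjecture for ruled surfaces*, J. Reine Angew. Math. 466 (1995).

[Ki] F. Kirwan, *Geometric invariant theory and the Atiyah–Jones conjecture*, The Sophus Lie Memorial Conference, 1994.

[KS] M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer, 1990.

[Li] J. Li, *The first two Betti numbers of the moduli spaces of vector bundles on surfaces*, Comm. Anal. Geom. 5 (1997).

[Mc] M. McCord, *Singular homology groups and homotopy groups of finite topological spaces*, Duke Math. J. 33 (1966).

[NY] H. Nakajima, K. Yoshioka, *Lectures on instanton counting*, CRM Proc. Lecture Notes 38, 2004.

[OG] K. O'Grady, *Moduli of vector bundles on projective surfaces: some basic results*, Invent. Math. 123 (1996).

[Sa] J. P. Santos, *Holomorphic bundles on the blown-up plane and the bar construction*, arXiv:1212.6878.

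[Sch] J. Schürmann, *Topology of Singular Spaces and Constructible Sheaves*, Birkhäuser, 2003.

[Se1] G. Segal, *K-homology theory and algebraic K-theory*, Lecture Notes in Math. 575, 1977.

[Se2] G. Segal, *The topology of spaces of rational functions*, Acta Math. 143 (1979).

[Sm] S. Smale, *A Vietoris mapping theorem for homotopy*, Proc. Amer. Math. Soc. 8 (1957).

[Ta] C. Taubes, *The stable topology of self-dual moduli spaces*, J. Differential Geom. 29 (1989).

[Ti] Y. Tian, *The based SU(n)-instanton moduli spaces*, Math. Ann. 298 (1994).

[Va] V. Vassiliev, *Complements of Discriminants of Smooth Maps*, Amer. Math. Soc., 1992.
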